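\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,bbm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\1}{\mathbbm{1}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fm}{\mathfrak m}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\cW}{\mathcal W}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\dist}{dist}

\begin{document}

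\title[Pleijel's theorem without equiregularity]{On Pleijel's theorem for smooth sub-Laplacians\\ without equiregularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the number of nodal domains of eigenfunctions of a sum of squares of smooth vector fields that satisfy H\"ormander's condition on a closed manifold of dimension at least two. We assume neither equiregularity nor analyticity. We prove Pleijel's theorem for every such operator of step two. For arbitrary step we prove Pleijel's bound outside an arbitrarily small proportion of spectral windows, and for a positive proportion of all eigenvalues. The constants depend only on the dimension, the step, the number of vector fields and the proportion discarded.

In the first part we obtain the bound at every energy where two limiting densities of states are regular, using neither a Weyl law nor a Faber--Krahn inequality. In the second part we study these densities by the orbit method.
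\end{abstract}

\maketitle

\section{Introduction}

\subsection{Short summary}~\\
Pleijel's theorem \cite{Pl} says that, in dimension at least two, Courant's bound on the number of nodal domains can be improved asymptotically by a fixed factor. Frank and Helffer \cite{FH} reduced the corresponding statement for \emph{equiregular} sub-Laplacians to an inequality between the Faber--Krahn and Weyl constants of Carnot groups, and verified that inequality for a family of groups.

Our aim is to remove equiregularity. Both ingredients of Pleijel's argument are then in difficulty. The eigenvalues may be governed by a neighborhood of the singular set, which for smooth vector fields can be any closed set with empty interior. Moreover, the local models at the scale of a wavelength need not be groups, and when they are groups they need not have dilations compatible with the operator. We therefore use a different argument.

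\subsection{The setting}~\\
Let $M$ be a closed connected $C^\infty$ manifold of dimension $n\geq2$, let $\mu$ be a measure with smooth positive density, and let $X_1,\dots,X_p$ be real $C^\infty$ vector fields. Our only hypothesis is H\"ormander's condition \cite{Ho}.

\begin{assumption}\label{hor}
The $X_j$ and their brackets of length at most $r$ span $T_xM$ for every $x\in M$.
\end{assumption}

We call such data a \emph{structure of type $(n,p,r)$}. Let $\lambda_1\leq\lambda_2\leq\dots$ be the eigenvalues of
$$
-\Delta=\sum_{j=1}^pX_j^\star X_j\qquad\text{in } L^2(M,\mu)\,,
$$
and let $\nu_k$ be the largest number of nodal domains of a real eigenfunction with eigenvalue $\lambda_k$. Since unique continuation may fail, the Courant bound available in this generality is $\nu_k\leq k+{\rm mult}(\lambda_k)-1$; see \cite{EL} and \cite[Theorem 2.4]{FH}.

\subsection{Earlier work}~\\
The Riemannian case is due to B\'erard and Meyer \cite{BM}, and the sub-Riemannian question was raised in \cite{EL}. In the equiregular case, \cite[Theorem 4.1]{FH} bounds $\limsup\nu_k/k$ by the quotient of the integrals of a local Faber--Krahn density and of M\'etivier's local Weyl constant \cite{Me}. This quotient is less than one for the model groups $\mathbb H_n\times\R^k$ with four possible exceptions \cite[Theorem 7.2]{FH}, and for all but four groups of $H$-type \cite{Qiu}. The exceptions in \cite{FH} disappear under Pansu's isoperimetric conjecture, a proof of which has been announced by Chen, Kao and Lien \cite{CKL1,CKL2}.

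Beyond the equiregular case, Frank and Helffer \cite{FH2} treat Baouendi--Grushin operators whose degeneracy is so weak that the singular set does not contribute to the Weyl law. For the order of magnitude of the counting function of a general sub-Laplacian see \cite{FP}, and for Weyl laws in singular cases see \cite{CHT}.

\subsection{Main results}

\begin{theorem}\label{steptwo}
For all $n\geq2$ and $p$ there is a $\theta<1$ such that every structure of type $(n,p,2)$ satisfies
$$
\limsup_{k\to\infty}\frac{\nu_k}{k}\leq\theta\,.
$$
\end{theorem}

No condition is imposed on the set where the rank of $X_1,\dots,X_p$ drops. For instance, on a compact quotient of the Heisenberg group with $[X,Y]=Z$, the theorem applies to $X^2+Y^2-(fZ)^\star(fZ)$ for every smooth function $f$. Here the counting function is of the order of $\lambda^{3/2}\int(|f|+\lambda^{-1/2})^{-1}d\mu$.

For arbitrary step we have to discard some energies.

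\begin{theorem}\label{general}
For all $n\geq2$, $p$, $r$ and $\eta>0$ there is an integer $J$ with the following property. Take any structure of type $(n,p,r)$ and any sufficiently large $\lambda$, and divide $[\lambda,2\lambda]$ into $J$ intervals of equal length. Then, in all but at most $\eta J$ of these intervals, every eigenvalue $\lambda_k$ satisfies
$$
\nu_k\leq(1-J^{-1})\,k\,.
$$
\end{theorem}

\begin{theorem}\label{proportion}
For all $n\geq2$, $p$, $r$ there is a $c>0$ such that every structure of type $(n,p,r)$ satisfies
$$
\liminf_{K\to\infty}\ \frac1K\,\#\{k\leq K:\ \nu_k\leq(1-c)k\}\geq c\,.
$$
\end{theorem}

We expect Theorem \ref{steptwo} to hold for every $r$, but we have not proved this. Remark \ref{missing} describes what is missing. Our constants come from compactness arguments and are not explicit.

\subsection{Idea of the proof}~\\
Let $V$ be the span of the restrictions of an eigenfunction to its nodal domains. The quadratic form of $-\Delta-\lambda_k$ vanishes on $V$; the difference $k-\nu_k$ has been studied as a Morse index in \cite{BKS,CJM}. If $\nu_k$ is close to $k$, then nearly every wave with energy just below $\lambda_k$ is the low energy part of an element of $V$, and that element is an approximate eigenfunction. Any two elements of $V$ have vanishing Wronskian, so the approximate eigenfunctions in $V$ are locally proportional to each other. In a region that looks like a nilpotent group of dimension at least two, there are too many waves for this to be possible. Such regions always exist, and their share of the spectrum is at least an inverse power of their size.

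\subsection{Organization}~\\
Part \ref{part1} contains the nilpotent approximation (Section \ref{s:nil}), a criterion for Pleijel's bound at a given energy (Section \ref{s:crit}) and its proof (Section \ref{s:proof}). Part \ref{part2} checks the hypotheses of the criterion (Section \ref{s:orbit}) and deduces the three theorems (Section \ref{s:end}).

\part{Pleijel's bound at regular energies}\label{part1}

\section{The nilpotent approximation at the scale of a wavelength}\label{s:nil}

The limits constructed in this section go back to \cite{RS,NSW,HN}; see also \cite{AMY,Mo}. We give proofs because we need the measures, the spectral kernels and uniformity in the structure. In this section $c$ and $C$ depend only on $(n,p,r)$.

\subsection{Rescaled vector fields}~\\
Let $\ff$ be the free nilpotent Lie algebra of step $r$ with generators $e_1,\dots,e_p$, and let $F$ be its simply connected group. Extend the generators to a basis $(e_a)$ of iterated brackets and declare it orthonormal. Let $d_a$ be the length of $e_a$ and $X_a$ the corresponding bracket of the vector fields. For $h>0$ define a linear map $\sigma$ from $\ff$ to vector fields by $\sigma e_a=h^{d_a}X_a$. We put
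$$
L=-h^2\Delta\,,\qquad\nabla=(hX_1,\dots,hX_p)\,.
$$
Distances and balls $B(x,s)$ refer to the Carnot--Carath\'eodory metric of the fields $hX_j$, and $A^s=\{x:\dist(x,A)<s\}$. We have
\begin{equation}\label{bracket}
[\sigma a,\sigma b]=\sigma[a,b]+\sum_cO(h)\,\sigma e_c\,,\qquad{\rm div}_\mu\,\sigma a=O(h)\,,
\end{equation}
where the errors are $O(h)$ in $C^\infty(M)$. Indeed, for $e_a,e_b$ there is no error if $d_a+d_b\leq r$. Otherwise $[e_a,e_b]=0$, and $[X_a,X_b]$ is a combination of the $X_c$ with smooth coefficients.

The evaluation $\sigma_x:\ff\to T_xM$ is onto. Its kernel $\fh_x$ lies in the Grassmannian $\Gr$ of subspaces of codimension $n$. Let $\omega_x=\sigma_x^*\mu_x\in\bigwedge^n\ff^*$, which is defined up to sign, and put
$$
\Lambda(x)=\Lambda_h(x)=|\omega_x|\,,\qquad dw=\Lambda^{-1}d\mu\,,\qquad\cN=w(M)\,.
$$

\begin{lemma}\label{flow}
Let $a:[0,1]\to\ff$ be bounded and measurable. Let $\Psi$ be the time-one flow of $\sigma a(s)$, and let $g\in F$ be the endpoint of the solution of $\dot g=g\,a(s)$ starting at the identity. Then for each $x$ there is a linear map $T=\Ad_g+O(h)$ of $\ff$ such that
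$$
\sigma_{\Psi(x)}=d\Psi_x\circ\sigma_x\circ T\,,\qquad\Psi^*\mu=(1+O(h))\mu\,.
$$
In particular, $\omega_{\Psi(x)}=\pm(1+O(h))\,T^*\omega_x$.
\end{lemma}

\begin{proof}
We have $\frac d{ds}\Psi_s^*\sigma b=\Psi_s^*[\sigma a(s),\sigma b]$. By \eqref{bracket}, $(\Psi_s^*\sigma b)(x)=\sigma_x(T_sb)$, where $\dot T_s=T_s({\rm ad}_{a(s)}+O(h))$ and $T_0=1$. The statement on $\mu$ follows from the bound on the divergence.
\end{proof}

If $a$ is piecewise constant, the errors are $O(h)$ together with all derivatives with respect to the values of $a$.

We will consider sequences of structures $M_i$ of a fixed type, together with scales $h_i\leq1/i$. Such a sequence is called \emph{admissible} if the following hold on $M_i$ for all $h\leq ih_i$ and $|a|\leq i$:
\begin{itemize}
\item The errors in \eqref{bracket} and Lemma \ref{flow} are at most $1/i$. So are the derivatives just mentioned, up to order $i$ and for at most $i$ pieces.
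\item For constant $a$, the field $\sigma a$ has no nonconstant orbit of period one.
\end{itemize}
For given $M_i$, both conditions hold whenever $h_i$ is small enough. For the second one, embed $M_i$ in a Euclidean space and use Yorke's theorem \cite{Y}: a nonconstant periodic orbit of a field with Lipschitz constant $\kappa$ has period at least $2\pi/\kappa$. From now on we fix an admissible sequence and often omit the index $i$.

\subsection{The limit spaces}~\\
For a subalgebra $\fh\in\Gr$ let $X=\exp(\fh)\backslash F$, with origin $o$. Elements of $\ff$ define vector fields on $X$. Let $L_X=-\sum_{j\leq p}e_j^2$, and let $m_X$ be the invariant measure that agrees at $o$ with the Euclidean volume of $\ff/\fh$. We write $B_X(s)$ for the ball around $o$.

\begin{lemma}\label{limit}
Let $x_i\in M_i$ and $\fh_{x_i}\to\fh$. Then $\fh$ is a subalgebra, and there are smooth maps $\Phi_i:X\to M_i$ with $\Phi_i(o)=x_i$ and the following properties. On any bounded open set, $\Phi_i$ is a diffeomorphism onto its image for large $i$. In $C^\infty_{\rm loc}(X)$,
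$$
\Phi_i^*\sigma b\to b\quad(b\in\ff)\,,\qquad\Lambda(x_i)^{-1}\Phi_i^*\mu\to m_X\,.
$$
If $s<s'<s''$, then $\Phi_i(B_X(s))\subset B(x_i,s')\subset\Phi_i(B_X(s''))$ for large $i$.
\end{lemma}

\begin{proof}
If $\sigma a$ and $\sigma b$ vanish at $x_i$, so does their bracket. Hence $\fh$ is a subalgebra by \eqref{bracket}. Choose a weak Malcev basis $b_1,\dots,b_n$ of $\ff$ relative to $\fh$ and put $g_l(t)=\exp(t_1b_1)\cdots\exp(t_lb_l)$. Then $t\mapsto o\cdot g_n(t)$ is a diffeomorphism from $\R^n$ onto $X$ \cite[Section 1.2]{CG}. Let
$$
\Psi_t=e^{t_n\sigma b_n}\circ\dots\circ e^{t_1\sigma b_1}\,,\qquad\Phi_i(t)=\Psi_t(x_i)\,.
$$
By Lemma \ref{flow}, with errors tending to zero in $C^\infty_{\rm loc}$,
$$
\partial_l\Phi_i=d\Psi_t\,\sigma_{x_i}\big(\Ad_{g_l(t)}b_l+o(1)\big)\,,\qquad
(\sigma b)\circ\Phi_i=d\Psi_t\,\sigma_{x_i}\big(\Ad_{g_n(t)}b+o(1)\big)\,.
$$
The same identities hold on $X$ without errors, so the vectors $\Ad_{g_l(t)}b_l$ form a basis modulo $\fh$. Thus $\Phi_i$ is a local diffeomorphism on bounded sets, and Cramer's rule gives the convergence of the vector fields. The convergence of the measures follows from $\Psi_t^*\mu=(1+o(1))\mu$.

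For injectivity we argue with periodic orbits, as in \cite{SS}. Suppose that $\Phi_i(t_i)=\Phi_i(t_i')$ with $t_i\to t$ and $t_i'\to t'$. The map $a\mapsto t\cdot\exp a$ is a surjective submersion $\ff\to X$. By the implicit function theorem there are bounded $a_i$ such that the flow of $\Phi_i^*\sigma a_i$ joins $t_i$ to $t_i'$ in time one. The image of this path is an orbit of period one, hence constant. Since $\Phi_i$ is an immersion, $t_i=t_i'$.

Finally, horizontal curves with the same bounded controls are asymptotically close. Chow's construction by commutators of flows shows that points which are close in the coordinates $t$ are close in distance, uniformly in $i$. These two facts give the inclusions.
\end{proof}

Integration along the fibers of $F\to X$ shows that $m_X(B_X(1/2))\geq c$ and $m_X(B_X(2))\leq C$, uniformly in $\fh$. Apply Lemma \ref{limit} with $sh_i$ in place of $h_i$ and use the compactness of $\Gr$. For each fixed $s>0$ and all large $i$ we obtain the estimate of \cite{NSW} with uniform constants,
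\begin{equation}\label{volume}
c\,\Lambda_{sh}(x)\leq\mu(B(x,s))\leq C\Lambda_{sh}(x)\qquad\text{for all }x\in M_i\,.
\end{equation}
In particular $\mu(B(x,2s))\leq C\mu(B(x,s))$. Since $\Ad_g$ is polynomial in $g$, Lemma \ref{flow} and \eqref{volume} also give, for fixed $s\geq1$ and large $i$,
\begin{equation}\label{wballs}
c\leq w(B(x,s))\leq Cs^C\,.
\end{equation}

\subsection{Spectral kernels}~\\
For $\psi\in C_c^\infty(\R)$ let $\cK^\psi$ and $\cK_X^\psi$ be the kernels of $\psi(L)$ and $\psi(L_X)$ with respect to $\mu$ and $m_X$.

\begin{lemma}\label{kernel}
In the situation of Lemma \ref{limit}, $\Lambda(x_i)\,\cK^\psi(\Phi_i(y),\Phi_i(y'))\to\cK_X^\psi(y,y')$ locally uniformly on $X\times X$.
\end{lemma}

\begin{proof}
For $f\in C_c^\infty(X)$ put $f_i=\Lambda(x_i)^{-1/2}f\circ\Phi_i^{-1}$. Then $\|Lf_i-(L_Xf)_i\|\to0$. Since $C_c^\infty(X)$ is a core for $L_X$, the transplanted resolvents converge strongly. Hence the kernels converge as distributions. The operators $L^j\psi(L)L^l$ are uniformly bounded, and H\"ormander's local estimates hold uniformly for the convergent fields $\Phi_i^*\sigma e_j$. So the kernels are bounded in $C^1_{\rm loc}$.
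\end{proof}

By Hulanicki's theorem \cite{Hu}, the convolution kernel $\kappa_\psi$ of $\psi(L_F)$ is a Schwartz function on $F\simeq\ff$. Let $\widehat\kappa_\psi$ be its Euclidean Fourier transform. Then
\begin{equation}\label{diag}
\cK_X^\psi(o,o)=\int_\fh\kappa_\psi=(2\pi)^{-n}\int_{\fh^\perp}\widehat\kappa_\psi\,.
\end{equation}

\begin{lemma}\label{dos}
Along a subsequence, the measures $\fn_i=\cN_i^{-1}\sum_k\delta_{h_i^2\lambda_k}$ converge vaguely to a locally finite measure $\fn_\infty$. Moreover,
\begin{equation}\label{nm}
\int\psi\,d\fn_\infty=\int_{\ff^*}\widehat\kappa_\psi\,d\fm\,,
\end{equation}
where $\fm$ is a tempered measure that is invariant under the coadjoint action and satisfies $\fm(sA)=s^n\fm(A)$ for $s>0$.
\end{lemma}

\begin{proof}
Let $\fm_i=(2\pi)^{-n}\cN_i^{-1}\int{\rm Leb}_{\fh_x^\perp}\,dw(x)$. By Lemma \ref{kernel} and \eqref{diag}, $\int\psi\,d\fn_i=\int\widehat\kappa_\psi\,d\fm_i+o(1)$. Pass to a subsequence along which the distribution of $\fh_x$ under $w/\cN_i$ converges. Then $\fm_i$ converges, tested against Schwartz functions, to a mixture $\fm$ of Lebesgue measures on $n$-dimensional subspaces. This measure is tempered and homogeneous.

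The measure $\Lambda(x)^{-1}{\rm Leb}_{\fh_x^\perp}$ is the Lebesgue measure on $\fh_x^\perp$ for which $\omega_x$ has unit volume. By Lemma \ref{flow}, $T^*$ maps it to the corresponding measure at $\Psi(x)$, up to a factor $1+o(1)$. Since $\Psi$ preserves $\mu$ up to such a factor, $\fm$ is invariant.
\end{proof}

We will also use finite speed of propagation \cite{Mel}: the kernel of $\cos(s\sqrt L)$ is supported in $\{\dist(x,y)\leq|s|\}$. By Fourier inversion it implies
\begin{equation}\label{tails}
\|\1_A\psi(L)\1_{A'}\|\leq C_{\psi,N}\dist(A,A')^{-N}\qquad\text{for every }N\,.
\end{equation}

\subsection{Regions that look like a group}~\\
The space $X$ is a group when $\fh$ is an ideal. The next lemma finds one such group which is seen on large regions of polynomially small weight.

\begin{lemma}\label{places}
After passing to a subsequence, there are an ideal $\fh_0\in\Gr$ and a constant $C_1$ with the following property. For each neighborhood $\cO$ of $\fh_0$ there are arbitrarily large $S$ such that, for all large $i$, some set $A\subset M_i$ satisfies
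$$
w(A)\geq S^{-C_1}\cN_i\qquad\text{and}\qquad\fh_x\in\cO\quad\text{for all }x\in A^S\,.
$$
\end{lemma}

\begin{proof}
Fix a large integer $S$ and a maximal $5S^2$-separated family $(x_j)$ in $M_i$. By \eqref{wballs} it has at least $cS^{-C}\cN_i$ points. For each $j$, the function $P(g)=\Ad_g^*\omega_{x_j}$ is a polynomial of bounded degree on $F$. Let $g_j$ maximize $|P|$ on the closure of $B_F(S^2)$. By dilation and the equivalence of norms on polynomials, the horizontal gradient of $P$ is at most $CS^{-2}|P(g_j)|$ on $B_F(2S^2)$. Therefore
\begin{equation}\label{almostfixed}
|\Ad_g^*P(g_j)-P(g_j)|=|P(g_jg)-P(g_j)|\leq CS^{-1}|P(g_j)|\qquad\text{for }g\in B_F(2S)\,.
\end{equation}
Let $y_j$ be the point reached from $x_j$ with the controls of a shortest path from the identity to $g_j$. Recall that $|P(g_j)|\geq|\omega_{x_j}|$. By Lemma \ref{flow}, for large $i$ and all $y\in B(y_j,2S)$, the unit vector $\omega_y/|\omega_y|$ is within $C/S$ of $\pm P(g_j)/|P(g_j)|$. In particular $\fh_y$ is within $C/S$ of $\fh_{y_j}$.

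Let $\mathfrak p_{i,S}$ be the uniform probability measure on the points $\fh_{y_j}\in\Gr$. By a diagonal argument we may assume that $\mathfrak p_{i,S}\to\mathfrak p_S$ for every $S$, and that $\mathfrak p_S\to\mathfrak p$ along a sequence $S\to\infty$. Choose $\fh_0$ in the support of $\mathfrak p$. By \eqref{almostfixed} it is invariant under all $\Ad_g$, so it is an ideal.

Given $\cO$, take an open neighborhood $\cO'$ of $\fh_0$ with closure inside the interior of $\cO$. Let $A$ be the union of the disjoint balls $B(y_j,1)$ with $\fh_{y_j}\in\cO'$. For large $S$ in our sequence and large $i$, these $j$ form a proportion at least $\mathfrak p(\cO')/2$ of all indices. The assertion follows from \eqref{wballs}.
\end{proof}

\section{A criterion for Pleijel's bound}\label{s:crit}

We fix an admissible sequence along which Lemmas \ref{dos} and \ref{places} hold. Let $G=F/\exp(\fh_0)$. This is a simply connected nilpotent group of dimension $n$, not necessarily stratified, and we write $|\cdot|$ for $m_G$. Define its density of states $\fn_G$ by
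$$
\int\psi\,d\fn_G=\cK_G^\psi(o,o)\,.
$$
If $G$ is not abelian, fix a nonzero central element $Z$ in the derived algebra of $\ff/\fh_0$. For $\delta>0$ let $\fn_G^\delta\leq\fn_G$ be the measure defined in the same way from the operators $\psi(L_G)\1(|\sqrt{-1}\,Z|\leq\delta)$.

\begin{definition}
Let $E\in[1,2]$ and $I_t=[E-t,E+t]$. We call $E$ \emph{regular} if
\begin{itemize}
\item[(R1)] $\liminf_{t\to0}t^{-1}\fn_G((E-t,E))>0$;
\item[(R2)] $\limsup_{t\to0}t^{-1}\big(\fn_\infty(I_t)+\fn_G(I_t)\big)<\infty$;
\item[(R3)] $G$ is abelian, or $\lim_{\delta\to0}\limsup_{t\to0}t^{-1}\fn_G^\delta(I_t)=0$.
\end{itemize}
\end{definition}

The following is the main result of the first part.

\begin{theorem}\label{criterion}
Let $E$ be regular. Then there is a $t\in(0,\frac12)$ such that, for all large $i$ and all $k$ with $h_i^2\lambda_k\in I_t$,
$$
\nu_k\leq\#\{j:\ h_i^2\lambda_j<E-t\}-t\,\cN_i\,.
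$$
\end{theorem}

For such $k$ we have $k\leq\cN_i\,\fn_i([0,3])\leq C\cN_i$, with $C$ independent of $i$. The theorem therefore gives
\begin{equation}\label{pleijelE}
\nu_k\leq(1-t/C)\,k\qquad\text{whenever }h_i^2\lambda_k\in I_t\,.
\end{equation}

\section{Proof of the criterion}\label{s:proof}

In this section all functions on $M$ are real, and $\|\cdot\|_U$ is the norm of $L^2(U,\mu)$.

\subsection{The span of the nodal pieces}~\\
Let $Lu=E'u$ with $E'\in[\frac12,3]$. Let $V$ be the span of the functions $u\1_D$, where $D$ runs through finitely many nodal domains of $u$. By \cite[Theorem 2.2]{FH}, $u\1_D$ lies in the closure of $C^1_c(D)$ in the form domain. Testing the equation with $\chi^2u\1_D$ and summing over $D$, we obtain
\begin{equation}\label{ims}
\|\nabla(\chi v)\|^2=E'\|\chi v\|^2+\|v\nabla\chi\|^2\qquad(v\in V,\ \chi\in C^\infty(M))\,.
\end{equation}
In particular the quadratic form of $L-E'$ vanishes on $V$. On each $D$ the elements of $V$ are multiples of $u$, so
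\begin{equation}\label{wronski}
v\nabla v'=v'\nabla v\quad\text{a.e.}\qquad(v,v'\in V)\,.
\end{equation}
To measure how far $v$ is from being an eigenfunction, put $z=(L+1)^{-1}(L-E')v$ and $\mathcal R[v]=z^2+|\nabla z|^2$. By the spectral theorem,
\begin{equation}\label{residual}
\int_M\mathcal R[v]\,d\mu\leq3\,\langle|L-E'|v,v\rangle\,.
\end{equation}

\begin{lemma}\label{rankone}
Let $\rho\geq1$ and $\delta>0$. There are a constant $\Gamma$ and a neighborhood $\cO$ of $\fh_0$ such that the following holds for large $i$. For every space $V$ as above and every $x$ with $\fh_x\in\cO$, there is a unit vector $\phi\in L^2(B(x,\rho))$ such that
$$
\|v\|_{B(x,\rho)}^2\leq\langle v,\phi\rangle^2+\delta\|v\|_{B(x,2\rho)}^2+\Gamma\int_{B(x,2\rho)}\mathcal R[v]\,d\mu\qquad\text{for all }v\in V\,.
$$
\end{lemma}

\begin{proof}
Let $q[v]$ be the sum of the last two terms. Diagonalize the form $\|\cdot\|_{B(x,\rho)}^2$ with respect to $q$ on $V/\ker q$. If at most one eigenvalue exceeds one, the inequality holds with $\phi$ the normalized restriction of the top eigenvector.

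So if the lemma fails, there are sequences with $i\to\infty$, $\Gamma_i\to\infty$ and $\fh_{x_i}\to\fh_0$, and functions $v_i,v_i'\in V_i$ which are orthonormal in $L^2(B(x_i,\rho))$ and satisfy $q[v_i],q[v_i']<1$. Pull them back by $\Phi_i$ and multiply by $\Lambda(x_i)^{1/2}$. They are then bounded in $L^2_{\rm loc}(B_G(2\rho))$, and by \eqref{ims} so are their horizontal gradients. By the subelliptic estimate, a subsequence converges strongly in $L^2_{\rm loc}$, with weak convergence of the gradients. We may also assume that the eigenvalues converge to some $E''$.

The limits $v,v'$ are linearly independent. Since $(L-E')v_i=(L+1)z_i$ and $\Gamma_i\to\infty$, they solve $L_Gv=E''v$ in $B_G(2\rho)$, and hence are smooth. They also satisfy \eqref{wronski}. Near a point where $v\neq0$, the quotient $v'/v$ has zero horizontal gradient and so equals a constant $c$.

By Bony's theorem \cite{Bo}, a solution of a H\"ormander equation with analytic coefficients on a connected open set vanishes identically if it vanishes on a nonempty open subset. Thus $v'=cv$ in $B_G(2\rho)$, a contradiction.
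\end{proof}

\subsection{Decay of correlations on the group}~\\
The next lemma is the only place where $n\geq2$ is used.

\begin{lemma}\label{mixing}
Let $E$ be regular and $K\geq2$. Let $\psi_\epsilon\in C_c^\infty(\R)$ satisfy $\1_{I_{K\epsilon}}\leq\psi_\epsilon\leq\1_{I_{2K\epsilon}}$. For every $\delta>0$ there is a $\rho\geq1$ such that, with $B=B_G(2\rho)$,
$$
\|\1_B\,\psi_\epsilon(L_G)^2\,\1_B\|_{\rm HS}\leq\delta\,\epsilon\,|B|
$$
for some sequence $\epsilon\to0$.
\end{lemma}

\begin{proof}
Let $k_\epsilon$ be the convolution kernel of $\psi_\epsilon(L_G)^2$. It is positive definite, and $c\epsilon\leq k_\epsilon(o)\leq CK\epsilon$ by (R1) and (R2). It is the matrix coefficient, in the regular representation, of the kernel $\xi_\epsilon$ of $\psi_\epsilon(L_G)$. Since $\|\nabla\xi_\epsilon\|^2\leq3\|\xi_\epsilon\|^2$, the functions $k_\epsilon/k_\epsilon(o)$ are uniformly Lipschitz. Along a sequence they converge locally uniformly to $k(g)=\langle\pi(g)\xi,\xi\rangle$, where $\pi$ is a unitary representation with cyclic unit vector $\xi$.

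We claim that $\pi$ has no finite-dimensional subrepresentation. If $G$ is abelian, $k$ is the Fourier transform of a measure with smooth density on an ellipsoid in $\R^n$. This measure has no atoms because $n\geq2$, which proves the claim.

If $G$ is not abelian, the restriction of $k$ to $\exp(\R Z)$ is the Fourier transform of a measure which, by (R3), has no atom at zero. As $Z$ is central and $\xi$ is cyclic, $\pi$ has no nonzero vector fixed by $\exp(\R Z)$. By Lie's theorem, a finite-dimensional unitary representation of $G$ is trivial on $[G,G]$. This proves the claim.

Hence $\pi\otimes\bar\pi$ has no invariant vector. Since $G$ has polynomial growth, there are radii $s_j\to\infty$ with $|B_G(s_j+s)|/|B_G(s_j)|\to1$ for every $s$. By the mean ergodic theorem, for $B=B_G(s_j)$,
$$
\frac1{|B|^2}\iint_{B\times B}|k(y^{-1}x)|^2\,dx\,dy=\Big\|\frac1{|B|}\int_B\pi(x)\xi\otimes\overline{\pi(x)\xi}\,dx\Big\|^2\longrightarrow0\,.
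$$
Take $2\rho=s_j$ with $j$ large, and then $\epsilon$ small.
\end{proof}

\subsection{Proof of Theorem \ref{criterion}}~\\
The parameters are chosen in the following order:
\begin{itemize}
\item a large $K$ and a small $\delta$;
\item $\rho$ from Lemma \ref{mixing}, and then $\Gamma$ and $\cO$ from Lemma \ref{rankone};
\item a small $\epsilon$ in the sequence of Lemma \ref{mixing};
\item a smaller $\cO$, and then a large $S$ from Lemma \ref{places};
\item $t=S^{-C_1-1}$, and finally a large $i$.
\end{itemize}
Constants $c,C$ without subscript may depend on the admissible sequence and on $E$, but not on these parameters. By Lemmas \ref{limit} and \ref{kernel}, shrinking $\cO$ makes any fixed finite family of kernels and volumes, on balls of fixed radius centered in $A^S$, as close as we wish to their counterparts on $G$.

Let $A$ be the set from Lemma \ref{places}. Consider the radii $R=8^jS^{1/2}\leq S/2$. There are at least $c\log S$ of them, and $S^{-C_1}\cN\leq w(A^s)\leq\cN$ for all $s>0$. So one of these radii satisfies
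\begin{equation}\label{doubling}
\cW:=w(A^{2R})\leq C\,w(A^{R/4})\,.
\end{equation}
Note that $t\,\cN\leq\cW/S$.

\medskip
\emph{Step 1. Waves just below the energy $E$.} By (R1) and (R2) there is a $\kappa>0$, independent of $\epsilon$, such that $\fn_G([E-\epsilon,E-\kappa\epsilon])\geq c\epsilon$. Choose a smooth function $0\leq\psi_0\leq1$ which equals one on this interval and is supported in $[E-2\epsilon,E-\kappa\epsilon/2]$. Put
$$
\Theta=\1_{A^{R/2}}\,\psi_0(L)^2\,\1_{A^{R/2}}\,.
$$
There is a radius $s=s(\epsilon)$ such that, for all $x\in A^S$,
$$
\Lambda(x)\,\cK^{\psi_0^2}(x,x)\leq2\int\psi_0^2\,d\fn_G\,,\qquad
\Lambda(x)\int_{B(x,s)}|\cK^{\psi_0^2}(x,y)|^2\,d\mu(y)\geq\frac12\int\psi_0^4\,d\fn_G\,.
$$
We may assume $R/4\geq s$. Then \eqref{doubling} gives $\Tr\Theta\leq C\epsilon\cW$ and $\Tr\Theta^2\geq c\epsilon\cW$. As $0\leq\Theta\leq1$, at least $c\epsilon\cW$ eigenvalues of $\Theta$ are larger than a constant $c$.

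Let $\mathcal F$ be the image under $\psi_0(L)$ of the span of the corresponding eigenvectors. For $y$ in this span, $\|\psi_0(L)y\|^2=\langle\Theta y,y\rangle\geq c\|y\|^2$. Together with \eqref{tails}, this gives
\begin{equation}\label{F}
\dim\mathcal F\geq c\epsilon\cW\,,\qquad\|f\|_{M\setminus A^R}\leq C_{\epsilon,N}S^{-N}\|f\|\quad(f\in\mathcal F)\,.
\end{equation}

\medskip
\emph{Step 2. Lifting the waves to $V$.} Suppose that the conclusion of the theorem fails. Then there is a space $V$, belonging to an eigenvalue $E'\in I_t$, with
$$
\dim V>{\rm rank}\,P_--t\,\cN\,,\qquad P_-:=\1(L<E-2t)\,.
$$
Let $V_0=V\cap\ker\1_{I_{2t}}(L)$. By (R2) it has codimension at most $Ct\cN$ in $V$. The form of $L-E'$ vanishes on $V$ and is positive on the range of $\1(L>E+2t)$, so $P_-$ is injective on $V_0$. Hence $P_-V_0$ has codimension at most $Ct\cN\leq C\cW/S$ in the range of $P_-$. This range contains $\mathcal F$, since $t$ is much smaller than $\epsilon$. Therefore
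$$
W:=\{v\in V_0:\ P_-v\in\mathcal F\}\qquad\text{has dimension}\quad D\geq c\epsilon\cW\,.
$$

Let $v\in W$ and $f=P_-v$. Using again that the form of $L-E'$ vanishes on $v$, we find
\begin{equation}\label{energy}
\langle|L-E'|v,v\rangle=2\langle(E'-L)f,f\rangle\leq6\epsilon\|f\|^2\,.
\end{equation}
Since $|L-E'|\geq t$ on the spectral support of $v$, it follows that $\|v\|^2\leq t^{-1}\|f\|^2$. By \eqref{F},
$$
\|f\|^2=\langle v,f\rangle\leq\|v\|_{A^R}\|f\|+C_{\epsilon,N}\,t^{-1/2}S^{-N}\|f\|^2\,.
$$
Taking $N$ and then $S$ large, we obtain
\begin{equation}\label{twosided}
\tfrac14\|f\|^2\leq\|v\|_{A^R}^2\leq\|v\|^2\leq t^{-1}\|f\|^2\,.
\end{equation}

\medskip
\emph{Step 3. A region on which $W$ grows slowly.} Put $U_j=A^{R+jS^{1/4}}$ for $0\leq j\leq j_*:=\lfloor S^{1/4}\rfloor$. These sets are contained in $A^{2R}$. Let $Q_j$ be the quadratic form $\|\cdot\|_{U_j}^2$ on $W$. By \eqref{twosided}, $\det Q_{j_*}/\det Q_0\leq(4/t)^D$. Since $t$ is a power of $S$, for large $S$ there is a $j<j_*$ with
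$$
\det Q_{j+1}/\det Q_j\leq(4/t)^{D/j_*}\leq2^{D/2}\,.
$$
All eigenvalues of $Q_{j+1}$ relative to $Q_j$ are at least one, so at most $D/2$ of them exceed two. Write $U=U_j$ and $U'=U_{j+1}$. We obtain a subspace $W'\subset W$ of dimension $D'\geq c\epsilon\cW$ on which, by \eqref{energy} and \eqref{twosided},
\begin{equation}\label{Wprime}
\|v\|_{U'}^2\leq2\|v\|_U^2\,,\qquad\|v\|^2\leq4t^{-1}\|v\|_U^2\,,\qquad\langle|L-E'|v,v\rangle\leq24\epsilon\|v\|_U^2\,.
\end{equation}
Let $(v_\alpha)$ be a basis of $W'$ that is orthonormal in $L^2(U)$.

\medskip
\emph{Step 4. Counting.} Let $(x_l)$ be a maximal $\rho$-separated subset of $U$ and put $B_l=B(x_l,\rho)$. The balls $B_l$ cover $U$. The balls $B(x_l,2\rho)$ lie in $U'$, and by \eqref{volume} their overlap is at most $C$. The balls $B(x_l,\rho/2)$ are disjoint and have $w$-measure at least $\frac12|B_G(\rho/4)|\geq c|B_G(2\rho)|$. So there are at most $C\cW/|B_G(2\rho)|$ indices $l$.

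Let $\phi_l$ be the function given by Lemma \ref{rankone} for $B_l$. Summing that lemma over $l$ and $\alpha$, and using \eqref{residual} and \eqref{Wprime}, we get
\begin{equation}\label{count}
D'=\sum_\alpha\|v_\alpha\|_U^2\leq\sum_{l,\alpha}\langle v_\alpha,\phi_l\rangle^2+C(\delta+\Gamma\epsilon)D'\,.
\end{equation}
With $\psi=\psi_\epsilon(L)$ as in Lemma \ref{mixing}, decompose
$$
\langle v_\alpha,\phi_l\rangle=\langle(1-\psi)v_\alpha,\phi_l\rangle+\langle\1_{U'}v_\alpha,\psi\phi_l\rangle+\langle v_\alpha,\1_{M\setminus U'}\psi\phi_l\rangle\,.
$$

By \eqref{Wprime}, $\|(1-\psi)v_\alpha\|^2\leq24\epsilon/(K\epsilon-t)\leq48/K$. By the bounded overlap, the squares of the first terms sum to at most $CD'/K$.

For the second terms, the first bound in \eqref{Wprime} and Lemma \ref{mixing} give
$$
\sum_\alpha\langle\1_{U'}v_\alpha,\psi\phi_l\rangle^2\leq2\|\psi\phi_l\|^2\leq2\|\1_{B_l}\psi^2\1_{B_l}\|_{\rm HS}\leq4\delta\epsilon\,|B_G(2\rho)|\,.
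$$
The sum over $l$ is at most $C\delta\epsilon\cW$.

For the third terms, note that $\dist(B_l,M\setminus U')\geq S^{1/4}/2$. By \eqref{tails} and the second bound in \eqref{Wprime},
$$
\sum_\alpha\langle v_\alpha,\1_{M\setminus U'}\psi\phi_l\rangle^2\leq4t^{-1}\|\1_{M\setminus U'}\psi\phi_l\|^2\leq C_{\epsilon,K}\,S^{-1}\,.
$$

Inserting these three bounds into \eqref{count}, we arrive at
$$
D'\leq C\big(\delta+\Gamma\epsilon+K^{-1}\big)D'+C\delta\,\epsilon\cW+C_{\epsilon,K}\,S^{-1}\cW\,.
$$
Since $D'\geq c\epsilon\cW$, this is impossible if the parameters are chosen in the order given above. \qed

\part{Densities of states of nilpotent groups}\label{part2}

\section{Which energies are regular}\label{s:orbit}

\subsection{Decomposition into orbits}~\\
We use the orbit method as presented in \cite{CG}; for its use in counting eigenvalues see \cite{LMN,BL}. Let $O\subset\ff^*$ be a coadjoint orbit of dimension $2d(O)$, with Liouville measure $\beta_O$ and irreducible representation $\pi_O$. The orbit is closed and $\beta_O$ is tempered. The operator $\pi_O(L_F)$ has discrete spectrum $E_1(O)\leq E_2(O)\leq\dots$, and Kirillov's character formula reads
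\begin{equation}\label{kirillov}
\sum_j\psi(E_j(O))=\int_O\widehat\kappa_\psi\,d\beta_O\,.
\end{equation}

By \eqref{diag}, the measure $\fn_G$ is also of the form \eqref{nm}, with $\fm=(2\pi)^{-n}{\rm Leb}_{\fh_0^\perp}$. Let $\fn$ be either $\fn_\infty$ or $\fn_G$. The corresponding invariant measure disintegrates as $\fm=\int\beta_O\,d\bar\fm(O)$, and \eqref{kirillov} gives
\begin{equation}\label{branches}
\fn(I)=\int\#\{j:\ E_j(O)\in I\}\,d\bar\fm(O)\,.
\end{equation}
For $\fn_G$, the measure $\bar\fm$ is the Plancherel measure of $G$. It lives on orbits with $2d(O)\leq n$, and $\fn_G^\delta$ is obtained by keeping only the orbits on which $|\ell(Z)|\leq\delta$. Since the hyperplane $\ell(Z)=0$ is a null set,
\begin{equation}\label{deltazero}
\fn_G^\delta([0,3])\to0\qquad\text{as }\delta\to0\,.
\end{equation}

Scalar multiplication by $s>0$ maps orbits to orbits, and $\beta_{sO}(sA)=s^{d(O)}\beta_O(A)$. The homogeneity of $\fm$ therefore implies, for every nonnegative Borel function $H$,
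\begin{equation}\label{rays}
\int H(O)\,d\bar\fm(O)=\int s^{n-d(O)}H(sO)\,d\bar\fm(O)\,.
\end{equation}

\subsection{The lower bound}

\begin{proposition}\label{lower}
Condition {\rm(R1)} holds for every $E$.
\end{proposition}

\begin{proof}
Fix an orbit $O\neq\{0\}$. By \eqref{kirillov},
$$
\sum_j\psi(E_j(sO))=s^{d(O)}\int_O\widehat\kappa_\psi(s\ell)\,d\beta_O(\ell)\,.
$$
The right side is smooth in $s>0$. It tends to zero as $s\to\infty$, because $O$ has positive distance from the origin. Thus $E_1(sO)\to\infty$.

Given $s_0$, choose $b>E$ outside the spectrum of $\pi_{s_0O}(L_F)$. For $s$ near $s_0$, no eigenvalue is close to $b$, the number of eigenvalues below $b$ is constant, and their power sums are smooth in $s$. These eigenvalues are therefore the roots of a monic polynomial with smooth coefficients and only real roots. By Bronshtein's theorem \cite{Br,PR}, the ordered roots of such a polynomial are locally Lipschitz. Hence $s\mapsto\min\{E_1(sO),E\}$ is locally Lipschitz.

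Since $G$ has polynomial growth, $0$ lies in the spectrum of $L_G$, and so $\fn_G([0,E/2))>0$. Consequently, for some $s_1>1$, the set $\mathcal A$ of orbits with $E_1(O)<E/2$ and $E_1(s_1O)\geq E$ has positive Plancherel measure. For $O\in\mathcal A$ and $t<E/2$, the Lipschitz property gives
$$
\big|\{s\in[1,s_1]:\ E-t<E_1(sO)<E\}\big|\geq c(O)\,t\,,\qquad c(O)>0\,.
$$
Apply \eqref{rays} to the integrand in \eqref{branches}, use $s^{n-d(O)}\geq1$, and integrate over $s\in[1,s_1]$. We find that $(s_1-1)\,\fn_G((E-t,E))$ is at least the integral over $\mathcal A$ of the left side above. Fatou's lemma completes the proof.
\end{proof}

\subsection{The upper bounds}

\begin{proposition}\label{regular}
Almost every $E\in[1,2]$ is regular. If $r=2$, every $E\in[1,2]$ is regular.
\end{proposition}

\begin{proof}
By Lebesgue's differentiation theorem, (R2) holds almost everywhere. The derivative of $\fn_G^\delta$ exists almost everywhere and decreases as $\delta$ decreases. Its integral over $[1,2]$ tends to zero by \eqref{deltazero}. This gives (R3) almost everywhere.

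Now let $r=2$ and $\ell\in O$. Consider the skew-symmetric matrix $(\ell([e_j,e_l]))_{j,l\leq p}$. Let $\pm\sqrt{-1}\,b_1,\dots,\pm\sqrt{-1}\,b_d$ be its nonzero eigenvalues, with $b_j>0$, and let $\ell_0$ be the projection of $(\ell(e_j))_{j\leq p}$ onto its kernel. Then $\pi_O(L_F)$ is a harmonic oscillator with eigenvalues
$$
\sum_{j=1}^d(2k_j+1)\,b_j+|\ell_0|^2\,,\qquad k_j\in\{0,1,2,\dots\}\,.
$$
Both $b_j$ and $\ell_0$ are homogeneous of degree one in $\ell$. Hence $E_j(sO)\geq sE_j(O)$ for $s\geq1$. By \eqref{branches} and \eqref{rays},
$$
\fn([0,s\tau])=\int s^{n-d(O)}\,\#\{j:\ E_j(sO)\leq s\tau\}\,d\bar\fm(O)\leq s^n\,\fn([0,\tau])
$$
for $\tau>0$ and $s\geq1$. The same inequality holds for $\fn_G^\delta$, because $|s\ell(Z)|\leq\delta$ implies $|\ell(Z)|\leq\delta$. So each of $\fn_\infty$, $\fn_G$ and $\fn_G^\delta$ satisfies $\fn(I_t)\leq Ct\,\fn([0,3])$ for small $t$. This proves (R2), and (R3) follows from \eqref{deltazero}.
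\end{proof}

\section{Proofs of the main results}\label{s:end}

Each proof is by contradiction. The negation of the statement provides, for every $i$, a structure $M_i$ and arbitrarily small scales. We choose a scale $h_i$ that makes the sequence admissible and pass to a subsequence as in Section \ref{s:crit}.

\begin{proof}[Proof of Theorem \ref{steptwo}]
If the theorem fails, then for each $i$ there is a structure of type $(n,p,2)$ with infinitely many $k$ such that $\nu_k>(1-1/i)k$. Choose such a $k$ large and put $h_i=\lambda_k^{-1/2}$. The energy $E=1$ is regular by Proposition \ref{regular}, so \eqref{pleijelE} gives a contradiction for large $i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
If the theorem fails for some $\eta$, then for $J=i$ there are a structure $M_i$ and arbitrarily large $\lambda$ for which more than $\eta i$ intervals are exceptional. Put $h_i=\lambda^{-1/2}$, so that the rescaled intervals have length $1/i$ and divide $[1,2]$.

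By Proposition \ref{regular} there is a compact set of regular energies whose measure exceeds $1-\eta$. Cover it by finitely many intervals $(E-t/2,E+t/2)$, where $E$ is regular and $t=t(E)$ is as in Theorem \ref{criterion}. For large $i$, every rescaled interval that meets the compact set lies in one of the corresponding $I_t$. By \eqref{pleijelE} it is not exceptional. Fewer than $\eta i$ intervals miss the compact set, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{proportion}]
If the theorem fails, there are structures $M_i$ and arbitrarily large $K$ such that fewer than $K/i$ indices $k\leq K$ satisfy $\nu_k\leq(1-1/i)k$. Choose $h_i$ with $h_i^2\lambda_K=3$. Then $K\leq C\cN_i$.

Take a regular $E$ and the corresponding $t$. By (R1) there is a smooth $\psi$ with $0\leq\psi\leq\1_{I_t}$ and $\int\psi\,d\fn_G>0$. Lemmas \ref{kernel} and \ref{places}, applied with one fixed $S$, give $\Tr\psi(L)\geq c\,w(A)\geq c'\cN_i$, with $c'>0$ independent of $i$. So at least $c'\cN_i\geq c'K/C$ eigenvalues of $L$ lie in $I_t$. Their indices are below $K$, and they all satisfy \eqref{pleijelE}. This is a contradiction for large $i$.
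\end{proof}

\begin{remark}
The criterion also covers the setting of \cite{FH}. For an equiregular structure of homogeneous dimension $Q$, the subspaces $\fh_x$ converge uniformly, as $h\to0$, to graded subspaces with quotients of homogeneous dimension $Q$. If the $h_i$ are small enough, the dilations then show that $\fn_\infty$ and $\fn_G$ are multiples of $d(\tau^{Q/2})$. For homogeneous $Z$ they also show that $\fn_G^\delta([0,s\tau])\leq s^{Q/2}\fn_G^\delta([0,\tau])$ when $s\geq1$. So every energy is regular, and the conclusion of Theorem \ref{steptwo} holds in any step, with $\theta=\theta(n,p,r)$.
\end{remark}

\begin{remark}\label{missing}
For general structures with $r\geq3$, Theorem \ref{criterion} says nothing at the null set of energies where (R2) or (R3) fails. We do not know that the functions $s\mapsto E_j(sO)$ are increasing, nor even that they cannot be constant on an interval. The existence of a closed geodesic in a simply connected nilpotent group \cite{Wh} suggests that they can have critical points. To remove the exceptional intervals from Theorem \ref{general}, one would have to treat these energies by another argument.
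\end{remark}

\end{document}
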